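\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ii}{{\rm i}}
\newcommand{\q}{{\bf q}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\arccosh}{\operatorname{arccosh}}
\def\cqfd{\hfill$\Box$}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\title{Embedded constant mean curvature surfaces with finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\em Abstract: for every $g\geq 1$, we construct a complete, properly embedded surface of genus $g$ in euclidean space, with non-zero constant mean curvature, whose ends are all asymptotic to round cylinders. These surfaces have finite total curvature. This answers a question of Schoen in the negative.}

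\section{Introduction}
There are many complete embedded minimal surfaces in $\R^3$ with finite total curvature. For non-zero constant mean curvature (CMC), the situation looks very different. By the work of Meeks \cite{meeks} and Korevaar, Kusner and Solomon \cite{kks}, each end of a properly embedded CMC surface of finite topology converges to a Delaunay unduloid. The Gauss curvature $K$ of an unduloid is periodic, so $\int|K|$ can only be finite if every end converges to a cylinder, the unduloid with the largest neck. Schoen asked whether the sphere and the cylinder are the only complete embedded, or even Alexandrov-embedded, CMC surfaces with $\int|K|<\infty$ (see \cite{gks-cyl}).
\medskip

Some form of embeddedness is needed in this question, as the bubbletons of Sterling and Wente \cite{sterling-wente} show. The answer is yes for surfaces with at most two ends \cite{meeks,kks}. It is also yes in genus zero with three ends, where at most one end can be cylindrical \cite{gks-tri}. In the other direction, Gro\ss e-Brauckmann, Kusner and Sullivan \cite{gks-cyl} proposed a family of Alexandrov-embedded counterexamples on the basis of numerical experiments. We are not aware of a proof that these, or any other counterexamples, exist. The gluing constructions of Kapouleas \cite{kapouleas}, Mazzeo and Pacard \cite{mazzeo-pacard} and Traizet \cite{traizet} give ends with small necks. Connected sums \cite{mpp} allow large necks, but the necksizes of the result are only close to those of the summands. We prove:

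\begin{theorem}
\label{thm1}
For every $g\geq 1$, there exists a complete, properly embedded surface $M\subset\R^3$ with constant mean curvature $\frac12$ such that:
\begin{enumerate}
\item $M$ has genus $g$ and $4g+2$ ends.
\item Each end converges exponentially to a round half-cylinder of radius $1$.
\item $\int_M|K|<\infty$.
\end{enumerate}
\end{theorem}

The surfaces are made of pairwise non-parallel cylinders, some of which touch, with a small catenoidal neck at each contact point. The example of genus one consists of three mutually tangent cylinders. A neck excites an oscillation of period $2\pi$ along each cylinder that it meets, and this turns the ends into unduloids. We place the necks so that these oscillations cancel. This is impossible on a cylinder with a single neck, so the method says nothing in genus zero.
\medskip

Our strategy resembles that of Traizet \cite{traizet}. He starts from a degenerate object for which the closing conditions hold trivially, and divides these conditions by the size $t$ of the perturbation. At $t=0$ they become explicit periods, and non-degeneracy of the period map allows one to solve them exactly for small $t$. A blow-up by $\frac1t$ then reveals a minimal surface with catenoidal ends. We deal with a different closing condition, namely that the ends be cylindrical. This raises two questions:
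\begin{enumerate}
\item What is the period map, and does it have non-degenerate zeros?
\item Does it control the nonlinear problem?
\end{enumerate}
They are answered by Propositions \ref{prop-examples} and \ref{prop-estimates}, respectively.

Unlike \cite{traizet}, we work with the mean curvature equation rather than with a DPW potential. Joining tangent CMC surfaces by a catenoid is due to Mazzeo, Pacard and Pollack \cite{mpp}. The splitting into an inner and an outer equation is in the style of del Pino, Kowalczyk and Wei \cite{dkw}, the use of Schauder's theorem follows \cite{kapouleas}, and the language of balanced configurations is that of \cite{traizet-nosym}. The proof relies on no gluing theorem from these papers, only on standard elliptic theory \cite{gt}.

\section{Non-degenerate configurations}
\label{sec-config}
\begin{definition}
A configuration is a family of pairwise non-parallel lines $\ell_1,\dots,\ell_n$, $n\geq2$, at mutual distances at least $2$, together with a weight $a_e^0>0$ for each element $e$ of the set $E$ of pairs $\{i,j\}$ such that $\operatorname{dist}(\ell_i,\ell_j)=2$. The graph with vertices $1,\dots,n$ and edges $E$ is required to be connected.
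\end{definition}

Let $C_i$ be the cylinder of radius $1$ about $\ell_i$. If $e=\{i,j\}\in E$, then $C_i$ and $C_j$ touch at exactly one point $p_e$. The points $p_e$ are distinct, because the solid cylinders have disjoint interiors. We orient $\ell_i$ and let $x$ be the arclength coordinate along it, extended to $C_i$ by orthogonal projection. We choose the origin so that $\sum_{e\ni i}x(p_e)=0$.

Let $\mm_i$ be the 4-dimensional space of Killing fields spanned by the translations orthogonal to $\ell_i$ and the rotations about lines meeting $\ell_i$ at a right angle. The lines close to $\ell_i$ are parametrized by $\exp(b_i)\ell_i$ with $b_i\in\mm_i$, and we carry the coordinate $x$ along with $\exp(b_i)$. Our parameter vector is $\q=((b_i),(a_e))$, with central value $\q_0=(0,(a_e^0))$.

For $e=\{i,j\}\in E$, let $2+d_e(\q)$ be the distance between the two moved lines, and let $x_{i,e}(\q)$ be the abscissa on the $i$-th line of their common perpendicular. Define
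$$P_i(\q)=\sum_{e\ni i}a_e\,e^{\ii x_{i,e}(\q)}\in\C,\qquad
F=\big((d_e),(P_i)\big)\in\R^E\times\C^n.$$

Fix a finite group $G$ of isometries of $\R^3$ preserving the configuration. Its elements permute the lines and change $x$ into $\pm x$. So $G$ acts linearly on the parameters, it acts on $\R^E\times\C^n$ by permutations and conjugations, and $F$ is equivariant. We only need a non-trivial $G$ in genus one.

\begin{definition}
The configuration is balanced if $P_i(\q_0)=0$ for all $i$. It is non-degenerate if the image of $dF(\q_0)$ contains all $G$-invariant vectors. Equivalently, no non-zero $G$-invariant linear form vanishes on this image.
\end{definition}

\begin{remark}
Let $u$ be a Jacobi field on $C_i$ with a singularity $a_e\log r$ at each $p_e$, where $r$ is the distance to $p_e$. The 1-form $e^{\ii x}{*du}-u\,{*de^{\ii x}}$ is closed, and $2\pi P_i$ is the sum of its periods around these points. It must vanish if $u$ has no oscillating part at either end. In the DPW method, an unduloid end is cylindrical exactly when its monodromy is trivial at $\lambda=-1$. So $P_i=0$ plays the role at $\lambda=-1$ that the period conditions play in \cite{traizet}. We shall not use this interpretation.
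\end{remark}

\begin{theorem}
\label{thm2}
Consider a balanced, non-degenerate configuration. For every small enough $t>0$, there exists a complete, properly embedded surface $M_t$ with constant mean curvature $\frac12$ such that:
\begin{enumerate}
\item $M_t$ has genus $|E|-n+1$ and $2n$ ends. Each end converges exponentially to a half-cylinder of radius $1$, and $\int_{M_t}|K|<\infty$.
\item As $t\to0$, $M_t$ converges to $C_1\cup\dots\cup C_n$ on compact sets disjoint from the points $p_e$.
\item There are points $c_{e,t}\to p_e$ such that $\frac1t(M_t-c_{e,t})$ converges to a catenoid of waist radius $a_e^0$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm1} follows from Theorem \ref{thm2} and the next proposition.

\begin{proposition}
\label{prop-examples}
For every $g\geq1$, there exists a balanced, non-degenerate configuration with $2g+1$ lines and $3g$ edges.
\end{proposition}

Proof: we begin with lines which intersect. Fix a line $\ell_0$ and $2g$ distinct points $U_1,V_1,\dots,U_g,V_g$ on it. Choose points $W_1,\dots,W_g\notin\ell_0$ in $g$ distinct planes through $\ell_0$. Let $\ell_{2k-1}=(U_kW_k)$ and $\ell_{2k}=(V_kW_k)$. These $2g+1$ lines are pairwise non-parallel, and they only meet at the $3g$ vertices of the triangles $U_kV_kW_k$. Let $E$ be the corresponding set of pairs.

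For nearby oriented lines, with points $z_i$ and unit directions $\epsilon_i$, the signed distance
$$\delta_e=\frac{\langle z_j-z_i,\epsilon_i\times\epsilon_j\rangle}{|\epsilon_i\times\epsilon_j|},\qquad e=\{i,j\}\in E,$$
is a smooth function. On each line, fix one edge $e'$ and call spacings the differences $x_{i,e}-x_{i,e'}$ for $e\neq e'$. Let $\Theta$ be the map which takes the lines to the list of all signed distances and spacings.

The map $\Theta$ is a submersion at our lines. Indeed, the points $U_k,V_k$ on $\ell_0$ and the lengths $U_kW_k$, $V_kW_k$ can be varied freely. So the spacings can be varied freely while all $\delta_e$ remain zero. Moreover, pivoting a line $\ell_i$, $i\geq1$, about one of its two vertices, out of the plane of its triangle, changes $\delta_e$ at the other vertex at a non-zero rate and leaves the other signed distances equal to zero.

Hence, for large $\mu$, we can move the lines by $O(1/\mu)$ so that $\delta_e=2/\mu$ for all $e$ and the spacings have prescribed values modulo $2\pi/\mu$. We then dilate by $\mu$. The pairs in $E$ are now at distance $2$, the other pairs are far apart, $\Theta$ is still a submersion, and the spacings are whatever we wish modulo $2\pi$. We require, modulo $2\pi$, that:
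\begin{itemize}
\item on each $\ell_i$ with $i\geq1$, the two abscissae differ by $\pi$;
\item on $\ell_0$, the abscissae coming from $U_k$ and $V_k$ differ by $\pi$;
\item if $g\geq2$, the abscissae coming from $U_1$ and $U_2$ differ by $\frac\pi2$.
\end{itemize}
With all weights equal to $1$, this configuration is balanced.

If $g\geq2$, we take $G$ trivial. If $g=1$, we start from an isosceles triangle with apex $W_1$, oriented cyclically, and $G$ is generated by the half-turn about its axis of symmetry. This half-turn exchanges $\ell_1$ and $\ell_2$, reverses all three orientations and preserves signed distances. By averaging over $G$, the restriction of $\Theta$ to symmetric triples of lines is a submersion to the symmetric values. So the configuration above can be chosen symmetric.
\medskip

It remains to prove non-degeneracy. Consider a $G$-invariant linear form on the target of $F$ which vanishes on the image of $dF(\q_0)$. Its composition with $F$ can be written
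$$\sum_e\mu_ed_e+\sum_i\sum_{e\ni i}a_e\,k_i(x_{i,e}),$$
where $\mu_e\in\R$ and $k_i$ is a real combination of $\cos x$ and $\sin x$. Differentiating with respect to $a_e$ gives
\begin{equation}
\label{eq-k1}
k_i(x_{i,e})+k_j(x_{j,e})=0\qquad\mbox{for } e=\{i,j\}.
\end{equation}
Since $\Theta$ is a submersion, we may keep all $d_e$ fixed and vary the $x_{i,e}$ arbitrarily, up to adding a constant on each line. These constants do not matter, because $\sum_{e\ni i}k_i'(x_{i,e})=0$ by balancing. Therefore
\begin{equation}
\label{eq-k2}
k_i'(x_{i,e})=0\qquad\mbox{whenever } i\in e.
\end{equation}

If $g\geq2$, then $k_0'$ vanishes at two points which differ by $\frac\pi2$ modulo $2\pi$, so $k_0=0$. If $g=1$, the values of $k_0$ at its two contact points are equal by symmetry, and opposite because the points differ by an odd multiple of $\pi$. So they vanish, and $k_0=0$ by \eqref{eq-k2}. In both cases, \eqref{eq-k1} and \eqref{eq-k2} show that for $i\geq1$, $k_i$ has a double zero at the contact with $\ell_0$. Hence $k_i=0$. Finally $\mu_e=0$, because the $d_e$ can be varied independently.\cqfd

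\section{Background}
\subsection{Mean curvature}
We write $\cH$ for the sum of the principal curvatures, so the equation to solve is $\cH=1$. For the graph of a function $Z$ with its upward normal,
$$\cH=\cM(Z):=\operatorname{div}\frac{\nabla Z}{\sqrt{1+|\nabla Z|^2}}.$$
As long as $\nabla Z$ is bounded,
\begin{equation}
\label{eq-graph}
\begin{aligned}
\cM(Z)&=\Delta Z+O(|\nabla Z|^2|\nabla^2Z|),\\
d\cM(Z)&=\Delta+O(|\nabla Z|^2)\nabla^2+O(|\nabla Z|\,|\nabla^2Z|)\nabla.
\end{aligned}
\end{equation}

Let $S$ be a surface with constant $\cH=\cH_0$, unit normal $N$ and second fundamental form ${\rm II}$. Let $\xi$ be a transverse vector field. The value of $\cH$ on the displaced surface $p+\psi(p)\xi(p)$ is an affine function of $\nabla^2\psi$, whose coefficients are smooth functions of $(p,\psi,\nabla\psi)$. Writing $|\psi|_k=\sum_{j\leq k}|\nabla^j\psi|$, we have, when $|\psi|_1$ is small,
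\begin{equation}
\label{eq-taylor}
\cH=\cH_0+(\Delta_S+|{\rm II}|^2)\big(\langle\xi,N\rangle\psi\big)+O(|\psi|_1|\psi|_2).
\end{equation}
The constant only depends on local bounds for $S$ and $\xi$.

\subsection{Functional spaces on the cylinder}
\label{sec-cylinder}
We orient $C_i$ by its inward normal $N$ and use coordinates $(x,\theta)$. The Jacobi operator is $L=\partial_x^2+\partial_\theta^2+1$. The map $\beta\mapsto\langle\beta,N\rangle$ is an isomorphism from $\mm_i$ to the span of $\cos\theta$, $\sin\theta$, $x\cos\theta$, $x\sin\theta$.

Fix $x_0$ such that all contact points lie in $|x|<x_0-1$. Let $\chi_+(x)$ be a smooth function equal to $0$ for $x\leq x_0$ and to $1$ for $x\geq x_0+1$, and let $\chi_-(x)=\chi_+(-x)$. Let $Y$ be the space of real functions on $C_i$ with finite norm $\|f\|_Y=\|e^{|x|}f\|_{L^3}$. Note that $Y\subset L^1$. Let $X$ be the space of functions
$$u=\mathring u+\chi_+\langle\beta_+,N\rangle+\chi_-\langle\beta_-,N\rangle,\qquad\beta_\pm\in\mm_i,$$
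with finite norm $\|u\|_X=\||\mathring u|_2\|_Y+|\beta_+|+|\beta_-|$. No oscillating term $\cos x$ or $\sin x$ is allowed at infinity.

\begin{lemma}
\label{lem-cylinder}
There is a bounded operator $T:Y\to X$, commuting with the isometries of $C_i$ which preserve $|x|$, such that $LTf=f$ whenever $\int_{C_i}f\,e^{\ii x}=0$.
\end{lemma}

\subsection{Functional spaces on the catenoid}
\label{sec-catenoid}
Let $\Sigma$ be a catenoid of waist radius $\tau$, and let $r$ be the distance to its axis. Each half of $\Sigma$ is the graph of
$$h(r)=\tau\arccosh(r/\tau)$$
over the plane of the waist. The height is measured along a unit vector $\nu$ of the axis, and the two halves use opposite vectors. We orient $\Sigma$ by the normal $N$ with $\langle N,\nu\rangle>0$ on each half.

We fix a smooth vector field $\xi$ along $\Sigma$ with $\langle\xi,N\rangle>0$, equal to $N$ near the waist and to $\nu$ for $r\geq2\tau$. It is chosen once for $\tau=1$, invariant under the isometries of the catenoid, and transported by similarities. Let
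$$\cL v=(\Delta_\Sigma+|{\rm II}|^2)(\langle\xi,N\rangle v),\qquad
\langle v\rangle=\frac{|v|}{r^2}+\frac{|\nabla v|}{r}+|\nabla^2v|.$$
For $r\geq2\tau$ we have $\cL=d\cM(h)$, so \eqref{eq-graph} gives
\begin{equation}
\label{eq-Lcat}
\cL v=\Delta v+O(\tau^2r^{-2}\langle v\rangle),
\end{equation}
where $\Delta$ is the flat Laplacian. Define
$$\|f\|_*=\|(r/\tau)^{1/6}f\|_{L^3(\Sigma)},\qquad\|v\|_{**}=\|\langle v\rangle\|_*.$$
The rescaling $v(p)=\tau^{4/3}\widetilde v(p/\tau)$ preserves $\|\cdot\|_{**}$. We use it to identify the spaces for different values of $\tau$.

On dyadic annuli, rescaled to unit size, $\Sigma$ and $\xi$ are uniformly bounded with all their derivatives. So the Sobolev inequality and \eqref{eq-taylor} give, uniformly in $\tau$,
\begin{equation}
\label{eq-sobolev}
\frac{|v|}{r}+|\nabla v|\leq Cr^{1/3}\|v\|_{**},
\end{equation}
\begin{equation}
\label{eq-Qcat}
|\cH(\Sigma+\phi\,\xi)-\cL\phi|\leq C\Big(\frac{|\phi|}{r}+|\nabla\phi|\Big)\langle\phi\rangle,
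\end{equation}
the latter provided that $|\phi|/r+|\nabla\phi|$ is small.

\begin{lemma}
\label{lem-catenoid}
$\cL$ has a right inverse $T_\Sigma$, commuting with similarities, such that $\|T_\Sigma f\|_{**}\leq C\|f\|_*$ with $C$ independent of $\tau$.
\end{lemma}

Lemmas \ref{lem-cylinder} and \ref{lem-catenoid} are of a standard kind (compare \cite{mazzeo-pacard,mpp}). They are proved in Appendix \ref{appendix}.

\section{The ansatz}
The proof of Theorem \ref{thm2} occupies this section and the next two.

\subsection{Position of the necks}
For $i\in e$, let $\nu_{i,e}$ be the inward normal of $C_i$ at $p_e$, and let $\Pi_e=\nu_{i,e}^\perp$. We add five parameters for each edge. They describe a rigid motion $g_e$ close to the identity, composed of a rotation about a line through $p_e$ parallel to $\Pi_e$ and a translation. The neck will have center $g_e(p_e)$.

Near $p_e$ we use the coordinates $(y,z)\mapsto g_e(p_e+y+z\nu_{i,e})$, with $y\in\Pi_e$, and we let $r=|y|$. The moved cylinder $\exp(b_i)C_i$ is the graph of a smooth function $z=Z_{i,e}(y)$, with $\cM(Z_{i,e})=1$. For a function $Z$ of $y$, we write $jZ=(Z(0),\nabla Z(0))$. Let $o_{i,e}$ be the point of the moved cylinder above $y=0$, and set
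$$\widehat F=\Big((jZ_{i,e})_{i\in e},\ \Big(\sum_{e\ni i}a_e\,e^{\ii x(o_{i,e})}\Big)_{i}\Big).$$
This map vanishes at the central value.

At the central value, $\nabla^2Z_{i,e}(0)$ is the orthogonal projection on the direction of $\Pi_e$ orthogonal to $\ell_i$. Since $\ell_i$ and $\ell_j$ are not parallel, we can fix a small $r_0>0$ such that, for all parameters near the central value,
\begin{equation}
\label{eq-convex}
\nabla^2(Z_{i,e}+Z_{j,e})\geq 2c\,{\rm Id}\quad\mbox{for } r\leq4r_0,\ e=\{i,j\},
\end{equation}
with $c>0$. We also require that on each cylinder, the disks $r\leq4r_0$ are disjoint and contained in $|x|<x_0$.

\begin{lemma}
\label{lem-parameters}
For every small $G$-invariant vector $(m,\omega)$, there is a $G$-invariant value of the parameters $(\q,(g_e))$ at which $\widehat F=(m,\omega)$. It depends smoothly on $(m,\omega)$ and is the central value for $(m,\omega)=0$.
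\end{lemma}

Proof: first vary $g_e$ alone, by a translation $\dot y+\dot z\,\nu_{i,e}$ and a tilt $\dot\nu$ of $\nu_{i,e}$. The variations of $jZ_{i,e}$ and $jZ_{j,e}$ are
$$\big(-\dot z,\ \nabla^2Z_{i,e}(0)\dot y+\dot\nu\big)\quad\mbox{and}\quad
\big(\dot z,\ \nabla^2Z_{j,e}(0)\dot y-\dot\nu\big).$$
By \eqref{eq-convex}, this gives every pair whose first components add up to zero.

Next vary $\q$, and let $g_e$ follow the common perpendicular of the two lines and its midpoint. Then $jZ_{i,e}=(d_e/2,0)$ and $x(o_{i,e})=x_{i,e}$, so $\widehat F$ reduces to $F$. By non-degeneracy and averaging over $G$, these two kinds of variations together show that $d\widehat F$ maps the invariant variations onto the invariant vectors. The Implicit Function Theorem concludes.\cqfd
\medskip

From now on the parameters are given by Lemma \ref{lem-parameters}. We transport all objects attached to $C_i$ by $\exp(b_i)$ and keep the same notation. For small $t>0$, set
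$$\tau_e=t\,a_e,\qquad\rho=\sqrt t.$$
Let $\Sigma_e$ be the catenoid of waist radius $\tau_e$ with center $g_e(p_e)$ and axis $y=0$. We identify it with a fixed catenoid by $g_e$ and rescaling.

The unknowns are $m$, $\omega$, a function $u_i\in X$ on each $C_i$ and a function $v_e$ on each $\Sigma_e$. They range over the set $\cK_t$ of $G$-invariant families such that
\begin{equation}
\label{eq-K}
|m|\leq\Lambda t^{2/3},\quad|\omega|\leq t^{1/4},\quad\|u_i\|_X\leq t^{2/3},\quad\|v_e\|_{**}\leq\Lambda t^{2/3}.
\end{equation}
The large constant $\Lambda$ will be fixed later, and $t$ is always small enough in terms of $\Lambda$. In particular $|m|\leq\rho$. The letter $C$ and the symbol $O$ stand for constants independent of $t$, $\Lambda$ and the unknowns, whereas $C_\Lambda$ may depend on $\Lambda$. We omit the indices $i,e$ when there is no ambiguity. We fix a smooth function $\kappa:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

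\subsection{The cylindrical pieces}
Let $\xi$ be the vector field along $C_i$ equal to
$$N+\kappa(r/2r_0)\Big(\frac{\nu}{\langle\nu,N\rangle}-N\Big)$$
on each disk $r\leq4r_0$, where $\nu=\partial_z$, and equal to $N$ elsewhere. Then $\langle\xi,N\rangle=1$. On the disk $r\leq2r_0$, a displacement by $\psi\,\xi$ adds to $Z$ the function
$$\widehat\psi=\psi\sqrt{1+|\nabla Z|^2},\qquad\mbox{and}\qquad L\psi=d\cM(Z)\,\widehat\psi.$$
Let $\Gamma_{i,e}$ be the function on $C_i$, supported in the disk $r\leq2r_0$ around $o_{i,e}$, such that $\widehat\Gamma_{i,e}=\kappa(r/r_0)\log r$.

Let $C_i^*$ be $C_i$ minus the disks $r\leq2\rho$. The $i$-th cylindrical piece is parametrized on $C_i^*$ by
\begin{equation}
\label{eq-outer}
p\mapsto\exp\big(\chi_+(p)\beta_++\chi_-(p)\beta_-\big)\big(p+\psi(p)\xi(p)\big),\qquad
\psi=\mathring u_i+\sum_{e\ni i}\tau_e\Gamma_{i,e}.
\end{equation}
For $2\rho<r\leq r_0$, it is the graph of $Z+\widehat u+\tau\log r$.

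\subsection{The necks}
On the half of $\Sigma_e$ which faces $C_i$, define
$$\eta=1-\kappa(r/2\tau),\qquad\chi=\kappa(r/\rho),\qquad h_\infty=\tau\log(2r/\tau).$$
Let $w$ be the difference between $Z+\widehat u$ and its Taylor polynomial of degree one at $y=0$, and let
\begin{equation}
\label{eq-phi}
\phi=\eta\,w+\chi\,v+(1-\chi)(h_\infty-h).
\end{equation}
Near the waist $\phi=v$, so the definitions on the two halves agree. The neck is parametrized by $p\mapsto p+\phi(p)\xi(p)$ on the part $r\leq2\rho$ of $\Sigma_e$.

For $2\rho\leq r\leq r_0$, the same formula gives the graph of $h_\infty+w$. This coincides with the cylindrical piece if
\begin{equation}
\label{eq-match}
m_{i,e}+j\widehat u_i=\big(\tau_e\log(2/\tau_e),0\big).
\end{equation}
So when \eqref{eq-match} holds for all $i\in e$, the pieces fit together into a surface of class $W^{2,3}_{\rm loc}$, and their orientations agree.

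\section{The period problem}
\subsection{Formulation of the problem}
Whether or not \eqref{eq-match} holds, $\cH$ is defined on each piece. We use the coordinate $y$ to identify each half of a neck with a region of the corresponding cylinder. Define $A_i$ on $C_i$ and $B_e$ on $\Sigma_e$ by
$$A_i=\begin{cases}
0&\mbox{on the disks } r\leq\rho,\\
\cH-1-Lu-\chi\,\cL v&\mbox{on the annuli }\rho<r\leq2\rho,\\
\cH-1-Lu&\mbox{on } C_i^*,
\end{cases}$$
$$B_e=\begin{cases}
\cH-1-\eta\,Lu-\cL v&\mbox{for } r\leq\rho,\\
0&\mbox{for } r>\rho.
\end{cases}$$
Inspecting the three regions, we see that $\cH=1$ on all pieces as soon as
\begin{equation}
\label{eq-system}
Lu_i=-A_i,\qquad\cL v_e=-B_e.
\end{equation}
By Lemma \ref{lem-cylinder}, the obstruction to solving the first equation in $X$ is $\int A_ie^{\ii x}$. We divide it by $t$ (compare \cite{traizet}) and define
$$\widetilde P_i=-\frac{1}{2\pi t}\int_{C_i}A_i\,e^{\ii x}.$$
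Point 3 below says that as $t\to0$, this tends to the period $\omega_i=\sum_{e\ni i}a_ee^{\ii x(o_{i,e})}$.

\begin{proposition}
\label{prop-estimates}
For all elements of $\cK_t$, the pieces are immersed and:
\begin{enumerate}
\item $\|B_e\|_*\leq Ct^{2/3}+C_\Lambda t^{3/4}$.
\item $\|A_i\|_Y\leq C_\Lambda t^{3/4}$.
\item $|\widetilde P_i-\omega_i|\leq C_\Lambda t^{1/3}$.
\end{enumerate}
\end{proposition}

Proof: we first consider a neck, where $\tau\leq r\leq2\rho$. Since $W^{2,3}$ embeds in $C^{1,1/3}$, we have on the disk $r\leq r_0$
\begin{equation}
\label{eq-morrey}
\|\widehat u\|_{C^{1,1/3}}+\|\nabla^2\widehat u\|_{L^3}\leq Ct^{2/3}.
\end{equation}
Note that $t^{2/3}r^{1/3}\leq Cr$, because $r\geq\tau$. Let $D=1+|\nabla^2\widehat u|$ for $r\geq2\tau$, and $D=1$ for $r<2\tau$. Then
$$\frac{|w|}{r}+|\nabla w|\leq Cr,\qquad\langle\eta w\rangle\leq CD,\qquad\|D\|_{L^3(r\leq2\rho)}\leq Ct^{1/3}.$$
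On the annulus $\rho\leq r\leq2\rho$, we have $\langle h_\infty-h\rangle\leq C\tau^3\rho^{-4}\leq Ct$. Together with \eqref{eq-sobolev}, this gives
\begin{equation}
\label{eq-phibound}
\frac{|\phi|}{r}+|\nabla\phi|\leq C_\Lambda r,\qquad\|\langle\phi\rangle\|_{L^3(r\leq2\rho)}\leq C_\Lambda t^{1/3}.
\end{equation}
In particular the neck is immersed. Write
$$\cH-1=\eta\,Lu+\chi\,\cL v+R_1+R_2+R_3,$$
where
\begin{align*}
R_1&=\cL(\eta w)-1-\eta\,Lu,\\
R_2&=\cH-\cL\phi,\\
R_3&=\cL(\chi v)-\chi\,\cL v+\cL\big((1-\chi)(h_\infty-h)\big).
\end{align*}

By \eqref{eq-Lcat}, and since $\eta=1$ for $r\geq4\tau$, we have
$$\cL(\eta w)-1=\eta(\Delta w-1)+O(\tau^2r^{-2}D).$$
Moreover $|\nabla Z|\leq|m|+Cr\leq C\rho$, so \eqref{eq-graph} and \eqref{eq-morrey} give
$$\Delta w-1=(\Delta Z-\cM(Z))+\Delta\widehat u=Lu+O(\rho D)\qquad\mbox{for } r\geq2\tau.$$
Hence $|R_1|\leq C\tau^2r^{-2}D+C\rho D$. The two terms satisfy
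$$\|\tau^2r^{-2}D\,{\bf 1}_{r\leq\rho}\|_*\leq Ct^{2/3},\qquad\|\rho D\|_{L^3(r\leq2\rho)}\leq Ct^{5/6}.$$
By \eqref{eq-Qcat} and \eqref{eq-phibound},
$$\|R_2\|_{L^3(r\leq2\rho)}\leq C_\Lambda t^{5/6}.$$
For $r\leq\rho$ we have $B=R_1+R_2$ and $(r/\tau)^{1/6}\leq Ct^{-1/12}$. This proves Point 1.

On the annulus $\rho<r\leq2\rho$, we have $A=R_1+R_2+R_3$ and $\tau^2r^{-2}\leq C\rho$. Also $|R_3|\leq C\langle v\rangle+Ct$ there, so
$$\|R_3\|_{L^3}\leq C(\tau/\rho)^{1/6}\|v\|_{**}+Ct^{4/3}\leq C_\Lambda t^{3/4}.$$
The annulus has area $O(t)$. Using H\"older's inequality for the second bound, we obtain
\begin{equation}
\label{eq-annulus}
\|A\|_{L^3(\rho<r\leq2\rho)}\leq C_\Lambda t^{3/4},\qquad
\|A\|_{L^1(\rho<r\leq2\rho)}\leq C_\Lambda t^{17/12}.
\end{equation}
\medskip

We now consider $C_i^*$, and we set $r=4r_0$ outside the disks. The function $\psi$ in \eqref{eq-outer} satisfies $|\psi|_1\leq C(t/r+t^{2/3})\leq C\sqrt t$, so the piece is immersed. To first order, the normal displacement in \eqref{eq-outer} is $u+\sum\tau_e\Gamma_{i,e}$. For $|x|\geq x_0+1$, the piece is the image of the normal graph of $\mathring u$ by a rigid motion, and $Lu=L\mathring u$. So \eqref{eq-taylor} gives
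$$A_i=\sum_{e\ni i}\tau_eL\Gamma_{i,e}+Q,$$
with
$$|Q|\leq\begin{cases}
C\big(t/r+t^{2/3}\big)\big(t/r^2+t^{2/3}+|\mathring u|_2\big)&\mbox{if }|x|\leq x_0+1,\\
Ct^{2/3}|\mathring u|_2&\mbox{if }|x|\geq x_0+1.
\end{cases}$$
We integrate over $r>2\rho$, using H\"older's inequality and $1/r\in L^{3/2}_{\rm loc}$ for the term $(t/r)|\mathring u|_2$ in the second line:
\begin{equation}
\label{eq-Q}
\begin{aligned}
\|Q\|_Y&\leq C\big(t^2\rho^{-7/3}+t^{5/3}\rho^{-4/3}+t^{7/6}\big)\leq Ct^{5/6},\\
\|Q\|_{L^1}&\leq C\big(t^2\rho^{-1}+t^{5/3}|\log t|+t^{4/3}\big)\leq Ct^{4/3}.
\end{aligned}
\end{equation}
For $r\geq\rho$ we have $|\nabla Z|\leq Cr$. Since $\log r$ is harmonic, \eqref{eq-graph} shows that $L\Gamma_{i,e}=d\cM(Z)\widehat\Gamma_{i,e}$ is bounded on $C_i^*$, uniformly in $t$. With \eqref{eq-annulus} and \eqref{eq-Q}, this proves Point 2.

Finally $Le^{\ii x}=0$, so Green's formula on $C_i^*$ reduces the integral of $e^{\ii x}L\Gamma_{i,e}$ to a boundary term on the circle $r=2\rho$:
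$$\int_{C_i^*}e^{\ii x}L\Gamma_{i,e}=-2\pi\,e^{\ii x(o_{i,e})}+O(\rho|\log\rho|).$$
We multiply by $\tau_e=ta_e$, sum over $e$, and use the $L^1$ bounds in \eqref{eq-annulus} and \eqref{eq-Q}. This gives
$$\Big|\int_{C_i}A_ie^{\ii x}+2\pi t\,\omega_i\Big|\leq C_\Lambda t^{4/3},$$
which is Point 3.\cqfd

\subsection{Solution of the problem}
\begin{proposition}
\label{prop-solution}
One can choose $\Lambda$ so that for every small $t>0$, some element of $\cK_t$ satisfies \eqref{eq-match} and \eqref{eq-system}.
\end{proposition}

Proof: consider the map $(m,\omega,u,v)\mapsto(m',\omega',u',v')$ defined on $\cK_t$ by
$$m'_{i,e}=\big(\tau_e\log(2/\tau_e),0\big)-j\widehat u_i,\qquad\omega_i'=\omega_i-\widetilde P_i,$$
$$u_i'=-TA_i,\qquad v_e'=-T_{\Sigma_e}B_e.$$
All our constructions commute with $G$, so the image is $G$-invariant. By \eqref{eq-morrey}, Proposition \ref{prop-estimates} and Lemmas \ref{lem-cylinder} and \ref{lem-catenoid},
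$$|m'|\leq Ct^{2/3},\qquad|\omega'|\leq C_\Lambda t^{1/3},$$
$$\|u_i'\|_X\leq C_\Lambda t^{3/4},\qquad\|v_e'\|_{**}\leq Ct^{2/3}+C_\Lambda t^{3/4}.$$
Take $\Lambda=2C$, and then $t$ small. By \eqref{eq-K}, the map sends $\cK_t$ into itself.

The set $\cK_t$ is closed, bounded and convex in a separable reflexive Banach space. So it is compact and metrizable for the weak topology. Fix $t$ and consider a weakly convergent sequence in $\cK_t$. The finite-dimensional parameters converge, hence so do the coordinates $y$, the cut-off functions and the circles separating the regions. The functions $u_i$ and $v_e$ converge in $C^1$ on compact sets, and their second derivatives converge weakly in $L^3_{\rm loc}$. Now $A_i$ and $B_e$ are affine in these second derivatives, with coefficients which converge uniformly on compact subsets of each open region. They are also bounded for $\|\cdot\|_Y$ and $\|\cdot\|_*$. Hence they converge weakly to the functions associated with the limit. As $T$, $T_{\Sigma_e}$ and $f\mapsto\int fe^{\ii x}$ are bounded and linear, our map is weakly continuous.

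By the Schauder--Tychonoff Theorem, it has a fixed point. The equation $m'=m$ is \eqref{eq-match}. The equation $\omega'=\omega$ says that $\int A_ie^{\ii x}=0$, so $Lu_i=-A_i$ by Lemma \ref{lem-cylinder}. Finally $\cL v_e=-B_e$ by Lemma \ref{lem-catenoid}.\cqfd

\begin{remark}
The argument gives one solution for each small $t$. We do not claim that it is unique, or that it depends continuously on $t$.
\end{remark}

\section{Geometry of the immersion}
Let $M_t$ be the immersed surface given by Proposition \ref{prop-solution}. Locally it is the graph of a $W^{2,3}$ solution of $\cM=1$, so it is smooth by elliptic regularity. It is obtained from $n$ twice-punctured spheres by adding one neck for each edge of a connected graph. So it is connected, with genus $|E|-n+1$ and $2n$ ends.

\subsection{Convergence}
By \eqref{eq-K} and Lemma \ref{lem-parameters}, all parameters tend to their central value as $t\to0$. By \eqref{eq-outer}, the cylindrical pieces converge to the original cylinders, in the $C^1$ sense on compact sets disjoint from the points $p_e$.

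By \eqref{eq-phibound}, $|\phi|/t+|\nabla\phi|\to0$ on each region $r\leq{\rm const}\cdot t$. So after translation by $-g_e(p_e)$ and dilation by $\frac1t$, the neck converges to a catenoid of waist radius $a_e^0$, in the $C^1$ sense on compact sets. The rest of the surface leaves every compact set at this scale. This proves Points 2 and 3 of Theorem \ref{thm2}.

\subsection{Cylindrical ends}
\begin{proposition}
$M_t$ is complete and proper, each end converges exponentially to a half-cylinder of radius $1$, and $\int_{M_t}|K|<\infty$.
\end{proposition}

Proof: up to a rigid motion, each end is the normal graph of $\mathring u_i$ over a half of $C_i$, and $e^{|x|}|\mathring u_i|_2\in L^3$. By the Sobolev inequality, $|\mathring u_i|_1=O(e^{-|x|})$. By interior elliptic estimates for the equation $\cH=1$, the higher derivatives decay at the same rate. The cylinder is flat, so $K=O(e^{-|x|})$ on the end. The complement of the ends is compact.\cqfd

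\subsection{Embeddedness}
\begin{proposition}
For $t$ small enough, $M_t$ is embedded.
\end{proposition}

Proof: consider first the part of $M_t$ with $r\leq r_0$ near $p_e$, where $e=\{i,j\}$. It is described by \eqref{eq-phi}. The part which comes from $r\leq4\tau$ is embedded, because it converges to a piece of a catenoid after rescaling. The part which comes from $r\leq2\tau$ stays within distance $3\tau$ of the axis.

Over $2\tau\leq r\leq r_0$ there are two graphs, with heights $z_i$ and $z_j$ measured in opposite directions. We must show that $z_i+z_j>0$. In this region $h_\infty\geq h\geq\tau$. By \eqref{eq-convex}, the contributions of $Z_{i,e}$ and $Z_{j,e}$ to the two functions $w$ add up to at least $cr^2$. By \eqref{eq-morrey} and \eqref{eq-sobolev}, the contributions of $\widehat u$ and $v$ are at most $C_\Lambda t^{2/3}r^{4/3}$ in absolute value. Since $(1-\eta)r^2\leq16\tau^2$ and $t^{2/3}r^{4/3}\leq t^{1/3}(t+r^2)$, we get
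$$z_i+z_j\geq2\tau+c\,r^2-16c\,\tau^2-C_\Lambda t^{1/3}(t+r^2)>0.$$

Now remove the disks $r<r_0/2$ from the cylinders of the original configuration. On what remains of each cylinder, $M_t$ is parametrized by a map which moves a point $p$ by $o(1)(1+|x(p)|)$ and whose differential converges uniformly to that of the inclusion. This map is injective, because the intrinsic and extrinsic distances on a truncated cylinder are comparable. The lines are pairwise non-parallel, so two points $p$, $p'$ on different truncated cylinders satisfy
$$|p-p'|\geq c'(1+|x(p)|+|x(p')|)$$
for some $c'>0$. Hence their images are distinct for small $t$.

Finally, for small $t$, the part of $M_t$ with $r\leq r_0/2$ near $p_e$ can only meet the part with $r\leq r_0$ near the same point, which we have already treated.\cqfd
\medskip

This completes the proof of Theorem \ref{thm2}, and hence of Theorem \ref{thm1}.

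\appendix
\section{Appendix: the two linear problems}
\label{appendix}
In both proofs we decompose functions in Fourier series with respect to $\theta$. We treat the modes $|l|\leq1$ one by one and the modes $|l|\geq2$ together. It is enough to bound the solution in the relevant weighted $L^3$ norm, because the bounds on its derivatives then follow from interior $W^{2,3}$ estimates.
\medskip

Proof of Lemma \ref{lem-cylinder}: on the modes $|l|\geq2$, the operator $L$ is inverted by convolution with
$$-\frac1{4\pi}\sum_{|l|\geq2}\frac{e^{-\sqrt{l^2-1}\,|x|}}{\sqrt{l^2-1}}\,e^{\ii l\theta}.$$
This kernel is locally integrable and is $O(e^{-\sqrt3|x|})$ at infinity. Since $\sqrt3>1$, the convolution is bounded on $Y$ by Young's inequality.

On the modes $l=\pm1$ we convolve in $x$ with $\frac12|x|$, and on the mode $l=0$ with $\frac12\sin|x|$. Write $k(x)=x$ or $k(x)=\sin x$ accordingly, and let $f_l$ be the Fourier coefficient of $f$. For $x>0$ the result is
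$$\frac12\int_\R k(x-x')f_l(x')\,dx'+\int_x^\infty k(x'-x)f_l(x')\,dx',$$
and there is a similar formula for $x<0$. The second term is bounded in the weighted norm by Young's inequality. For $l=\pm1$, the first term is affine in $x$, and it defines $\beta_\pm$. For $l=0$, it is a combination of $\cos x$ and $\sin x$ which vanishes if $\int fe^{\ii x}=0$. We define $Tf$ as the sum of the convolutions, minus $\chi_\pm$ times this last term at each end. The operator $T$ has the required properties.\cqfd
\medskip

Proof of Lemma \ref{lem-catenoid}: by scaling, we may assume that $\tau=1$. Multiplication by $\langle\xi,N\rangle$ is an isomorphism for $\|\cdot\|_{**}$. In the conformal coordinates $(s,\theta)$ with $r=\cosh s$, the area element is $r^2ds\,d\theta$, and the Jacobi operator is $r^{-2}L_0$ with
$$L_0=\partial_s^2+\partial_\theta^2+2\sech^2s.$$
Since $2-\frac23-\frac16=\frac76$, what we need is a right inverse for
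$$L_0:(\cosh s)^{7/6}\,W^{2,3}(ds\,d\theta)\to(\cosh s)^{7/6}\,L^3(ds\,d\theta).$$

For $|l|\leq1$, we solve the ordinary differential equation with zero Cauchy data at $s=0$. The homogeneous solutions are $\tanh s$ and $1-s\tanh s$ for $l=0$, and $\sech s$ and $\sinh s+s\sech s$ for $l=\pm1$. So the kernel given by variation of constants is $O(e^{|s-s'|})$ for $s'$ between $0$ and $s$. As $\frac76>1$, Young's inequality gives the bound.

On the modes $|l|\geq2$, the operator $\partial_s^2+\partial_\theta^2$ is an isomorphism between these spaces, because its Green kernel is $O(e^{-2|s|})$ at infinity and $\frac76<2$. The potential $2\sech^2s$ is a compact perturbation, so $L_0$ has index zero. The homogeneous solutions in mode $l$ are spanned by $e^{\pm|l|s}(|l|\mp\tanh s)$, and every non-zero combination grows like $e^{|l||s|}$ at one end at least. So $L_0$ is injective on these modes, hence an isomorphism. The resulting right inverse commutes with the isometries of the catenoid.\cqfd

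\begin{thebibliography}{99}
\bibitem{dkw} M. del Pino, M. Kowalczyk, J. Wei: Concentration on curves for nonlinear Schr\"odinger equations. {\em Comm. Pure Appl. Math.} 60 (2007), 113--146.
\bibitem{gt} D. Gilbarg, N. Trudinger: {\em Elliptic partial differential equations of second order}. Second edition, Springer (1983).
\bibitem{gks-cyl} K. Gro\ss e-Brauckmann, R. Kusner, J. Sullivan: Constant mean curvature surfaces with cylindrical ends. In {\em Mathematical Visualization}, Springer (1998), 107--116.
\bibitem{gks-tri} K. Gro\ss e-Brauckmann, R. Kusner, J. Sullivan: Triunduloids: embedded constant mean curvature surfaces with three ends and genus zero. {\em J. Reine Angew. Math.} 564 (2003), 35--61.
\bibitem{kapouleas} N. Kapouleas: Complete constant mean curvature surfaces in Euclidean three-space. {\em Ann. of Math.} 131 (1990), 239--330.
\bibitem{kks} N. Korevaar, R. Kusner, B. Solomon: The structure of complete embedded surfaces with constant mean curvature. {\em J. Differential Geom.} 30 (1989), 465--503.
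\bibitem{mazzeo-pacard} R. Mazzeo, F. Pacard: Constant mean curvature surfaces with Delaunay ends. {\em Comm. Anal. Geom.} 9 (2001), 169--237.
\bibitem{mpp} R. Mazzeo, F. Pacard, D. Pollack: Connected sums of constant mean curvature surfaces in Euclidean 3 space. {\em J. Reine Angew. Math.} 536 (2001), 115--165.
\bibitem{meeks} W. H. Meeks III: The topology and geometry of embedded surfaces of constant mean curvature. {\em J. Differential Geom.} 27 (1988), 539--552.
\bibitem{sterling-wente} I. Sterling, H. Wente: Existence and classification of constant mean curvature multibubbletons of finite and infinite type. {\em Indiana Univ. Math. J.} 42 (1993), 1239--1266.
\bibitem{traizet-nosym} M. Traizet: An embedded minimal surface with no symmetries. {\em J. Differential Geom.} 60 (2002), 103--153.
\bibitem{traizet} M. Traizet: Gluing Delaunay ends to minimal $n$-noids using the DPW method. arXiv:1710.09261 (2017).
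\end{thebibliography}
\end{document}
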